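\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\dc}{{\rm d^c}}
\newcommand{\dd}{{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Embeddings of Stein manifolds]{Embeddings of Stein manifolds\\
with almost Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Stein manifold of dimension $n$ embeds properly in $\C^{2n+1}$
with a uniform tubular neighbourhood and with volume growth
$O(r^{2n}(\log r)^{n+\varepsilon})$. The exponent $n$ is optimal.
\end{abstract}

\maketitle

The purpose of this note is to determine how slowly the volume of an
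embedded Stein manifold can be made to grow. If $Y\subset\C^m$ is a
closed complex submanifold, we write $\Vol_Y(r)$ for the volume of
$Y\cap\{|p|<r\}$.

\begin{theorem}\label{thm}
Every Stein manifold of dimension $n\ge 1$ is biholomorphic to a closed
complex submanifold $Y\subset\C^{2n+1}$ with the following properties:
\begin{enumerate}
\item[(a)] $\Vol_Y(r)=O\big(r^{2n}(\log r)^{n+\varepsilon}\big)$ for
every $\varepsilon>0$;
\item[(b)] there is a constant $C$ such that, for all $p,q\in Y$,
$$\dist(q-p,T_pY)\le C\,\frac{(\log(e+|p|))^C}{1+|p|}\,|q-p|^2 .$$
\end{enumerate}
\end{theorem}

The embedding theorem of Remmert, Narasimhan and Bishop \cite{Nar}
\cite{Bis} comes with no estimate on the image, and neither do its
improvements in the dimension of the target \cite{EG} \cite{Sch}.
On the other hand, slow growth is known to be restrictive. By Stoll's
theorem \cite{Sto}, $\Vol_Y(r)=O(r^{2n})$ if and only if $Y$ is
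algebraic. By Sibony and Wong \cite{SW}, bounded holomorphic functions on
a connected $Y$ are constant if $\Vol_Y(r)=O(r^{2n}\log r)$. Theorem
\ref{thm} says that a few more logarithms remove every restriction. As
far as we know, even the existence of an embedding with polynomial volume
growth, or of one with bounded curvature, had not been established for a
general Stein manifold.

One cannot take $\varepsilon=0$ in (a), already for the unit ball and
whatever the dimension of the target.

\begin{proposition}\label{prop}
Let $Y\subset\C^m$ be a closed complex submanifold of dimension $n$ with
$\Vol_Y(r)=O\big(r^{2n}(\log r)^n\big)$. Then no smooth strictly
plurisubharmonic function on $Y$ is bounded from above.
\end{proposition}

This is a variant of the Liouville theorems of \cite{SW}, \cite{Dem} and
\cite{Tak}, obtained by the usual integration by parts. We include the
short proof.

Property (b) is Federer's criterion \cite[Thm.~4.18]{Fed}: it implies
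that $Y$ has an embedded tubular neighbourhood of constant positive
width. (For the corresponding question on isometric embeddings, see
\cite{Pet}.) The induced metric gives the following statement.

\begin{corollary}\label{cor}
Every Stein manifold carries a complete K\"ahler metric of bounded
geometry and polynomial volume growth, whose curvature tends to zero at
infinity.
\end{corollary}

Bounded geometry means that the injectivity radius is positive and that
the curvature and each of its covariant derivatives are bounded. This is a
K\"ahler counterpart of Greene's theorem \cite{Gre} on Riemannian
metrics. Greene uses a conformal change, which destroys the K\"ahler
condition when $n\ge 2$.

To prove Theorem \ref{thm}, we start from an arbitrary embedding and
compose it with an entire map. This map grows so fast that the whole
geometry of the initial embedding becomes negligible, and so regularly
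that its logarithmic derivatives are negligible too. It is built from two
functions $g_\pm$ with $|g_+|+|g_-|$ comparable to a radial weight. The
use of such lacunary pairs goes back to Ramey and Ullrich \cite{RU}, and
Abakumov and Doubtsov \cite{AD1} \cite{AD2} applied them to proper maps
with prescribed radial growth. For the genericity step we use a
Borel--Cantelli argument, as in \cite{HK}.

\subsection*{A sequence of radii}

Let $X$ be a Stein manifold of dimension $n$, realized as a closed
submanifold of some $\C^N$. We denote by $|z|$ the Euclidean norm, and we
set $\|z\|=\max_i|z_i|$ and
$$X_R=\{z\in X:\|z\|\le R\},\qquad
U_R=\{(z,v):z\in X_R,\ v\in T_zX,\ |v|=1\}.$$
These are compact subsets of manifolds of real dimensions $2n$ and
$4n-1$. Hence there is a nondecreasing function
$\mu:[1,\infty)\to[1,\infty)$ such that, for every $R\ge1$:
\begin{enumerate}
\item[(G1)] $R\le\mu(R)$;
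\item[(G2)] for $0<\eta\le1$, the set $X_R$ is covered by at most
$\mu(R)\eta^{-2n}$ sets of diameter $\le\eta$, and $U_R$ by at most
$\mu(R)\eta^{-(4n-1)}$ such sets;
\item[(G3)] $\dist(y-z,T_zX)\le\mu(R)|y-z|^2$ for $z\in X_R$ and $y\in X$;
\item[(G4)] $\int_{X_{R+1}}(\ddc\|z\|)^n\le\mu(R)$.
\end{enumerate}
In (G4) we use the Bedford--Taylor measure \cite{BT} of the continuous
plurisubharmonic function $\|z\|$ on $X$.

For $k\ge1$, let $s_k$ be the largest integer $s\in[0,k]$ such that
$\mu(e^{s+4})\le k\mu(e^4)$. This sequence is nondecreasing and tends to
infinity. Set
$$t_k=s_k+2\sum_{1\le i<k}\frac1{i^2},\qquad r_k=e^{t_k},\qquad r_0=0.$$
Since $2\sum i^{-2}<4$, we have for $k\ge1$
\begin{equation}\label{radii}
1\le r_k\to\infty,\qquad t_{k+1}-t_k\ge\frac{2}{k^2},\qquad
\mu(r_k)\le \mu(e^4)\,k .
\end{equation}
The manifold $X$ is the disjoint union of the shells
$$S_k=\{z\in X: r_{k-1}\le\|z\|<r_k\},\qquad k\ge1 .$$

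For quantities attached to an index $k\ge1$, we shall write $a\preceq b$
if $a\le B^kb$, where the constant $B$ does not depend on $k$ or on the
variables involved. Thus $\mu(r_k)\preceq1$ and $2^k\preceq1$. The letters
$C$ and $c$ denote positive constants, also independent of $k$.

\subsection*{Two entire functions}

Define, for $r\ge0$ and $\zeta\in\C$,
$$W(r)=\prod_{j\ge1}\max\Big(1,(r/r_j)^{2^j}\Big),\qquad
g_\pm(\zeta)=\prod_{j\ge1}\Big(1\pm(\zeta/r_j)^{2^j}\Big).$$
Because $r_j\to\infty$, the functions $g_\pm$ are entire. The function $W$
is continuous, nondecreasing and unbounded. We claim that
\begin{equation}\label{pair}
c\,W(|\zeta|)\le\max\big(|g_+(\zeta)|,|g_-(\zeta)|\big)\le C\,W(|\zeta|).
\end{equation}
Indeed, put $u_j=(\zeta/r_j)^{2^j}$ and $q_j=\exp(-2^j/j^2)$. The
intervals $I_j=(t_j-j^{-2},t_j+j^{-2})$ are disjoint by \eqref{radii}. If
$\log|\zeta|\notin I_j$, then either $|u_j|\le q_j$ or $|u_j|\ge q_j^{-1}$,
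so that for both signs
$$1-q_j\le\frac{|1\pm u_j|}{\max(1,|u_j|)}\le1+q_j .$$
At most one index $j$ is left. For that index the same quotient is
$\le2$ for both signs, and $\ge1$ for at least one of them. Since $q_j<1$
and $\sum q_j<\infty$, this proves \eqref{pair}.

We need two properties of $W$. First, $r_{k+1}-r_k\ge2/k^2\ge2^{-k}$. On
$[0,r_{k+1}]$ only the first $k$ factors of $W$ contribute, and $W=1$ on
$[0,1]$. Therefore
\begin{equation}\label{lip}
\log W\ \text{ is $2^{k+1}$-Lipschitz on }\ [0,r_k+2^{-k}].
\end{equation}
Second, for $k\ge3$ the factor of index $k-2$ gives
$$\log W(r_{k-1})\ge2^{k-2}(t_{k-1}-t_{k-2})\ge 2^{k-1}/k^2 .$$
Set $w(z)=W(\|z\|)$ and $L(z)=1+\log w(z)$. For all $k\ge 1$ we then have
\begin{equation}\label{big}
2^k\le C\,k^2L(z)\qquad\text{on } S_k .
\end{equation}
In particular, for every $B>1$ there are constants $M,C,C'$ such that
\begin{equation}\label{convert}
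B^k\le C\,L(z)^M\le C'\,w(z)^{1/2}\qquad\text{on } S_k .
\end{equation}
So the symbol $\preceq$ hides only a power of the logarithm of the weight.

\subsection*{A linear system}

Let $H$ be the set of the $2N$ functions $g_\pm(z_i)$ on $\C^N$. Let $V$
be the finite dimensional space spanned by the products $\ell h$, where
$\ell$ is affine and $h\in H\cup\{1\}$. Fix a Hermitian norm
$|\cdot|_V$ on $V$.

Take $z\in X_{r_k}$ and $f\in V$. By (G1), \eqref{pair} and \eqref{lip},
we have $|f|\preceq w(z)|f|_V$ on the polydisc of centre $z$ and radius
$2^{-k}$. The Cauchy inequalities give
\begin{equation}\label{cauchy}
|f(y)|+|Df(y)|+|D^2f(y)|\preceq w(z)\,|f|_V
\qquad\text{if } y\in\C^N,\ |y-z|\le2^{-k-1}.
\end{equation}

Fix an integer $A\ge2$. For $z\in S_k$, we consider three kinds of linear
forms on $V$:
\begin{align*}
\alpha_z(f)&=\frac{f(z)}{w(z)},\\
\beta_{z,v}(f)&=\frac{Df(z)v}{w(z)}, && v\in T_zX,\ |v|=1,\\
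\gamma_{z,y}(f)&=\frac{f(z)-f(y)}{w(z)}, &&
y\in X,\ \|y\|\le\|z\|,\ |y-z|\ge A^{-k}.
\end{align*}
All of them have norm $\succeq1$. To see this, use \eqref{pair} to choose
$h\in H$ with $|h(z)|\ge c\,w(z)$, and evaluate the three forms
respectively on the functions
$$h(\xi),\qquad h(\xi)\langle\xi-z,v\rangle,\qquad
h(\xi)\Big\langle\xi-y,\frac{z-y}{|z-y|}\Big\rangle$$
of $\xi\in\C^N$. These have norm $\preceq1$ in $V$, by (G1). The values
obtained are $h(z)/w(z)$ in the first two cases, and $|z-y|\,h(z)/w(z)$ in
the third.

Next, if the parameters ($z$, or $(z,v)$, or $(z,y)$) of two forms of the
same kind are at distance $d\le2^{-k-1}$, then the two forms are at
distance $\preceq d$. Indeed, the denominators have ratio $1+\theta$ with
$|\theta|\preceq d$, by \eqref{lip}. The numerators and their variations
are controlled by \eqref{cauchy}, applied at $z$ and, for $\gamma$, also
at $y$, where $w(y)\le w(z)$.

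Together with (G2), this shows that, for $0<\eta\le1$, the forms of a
given kind attached to $S_k$ are covered by a number $\preceq\eta^{-\nu}$
of sets of diameter $\le\eta$. Here $\nu=2n$ for $\alpha$, $\nu=4n-1$ for
$\beta$, and $\nu=4n$ for $\gamma$.

\subsection*{A generic choice}

For $F=(f_1,\dots,f_m)\in V^m$ and $\lambda\in V^*$, we write
$\lambda(F)=(\lambda(f_1),\dots,\lambda(f_m))$.

\begin{lemma}\label{lem}
Let $\nu<2m$ be an integer, and let $\Lambda_k\subset V^*$, $k\ge1$, be
sets of forms of norm $\succeq1$. Suppose that, for $0<\eta\le1$,
$\Lambda_k$ is covered by a number $\preceq\eta^{-\nu}$ of sets of
diameter $\le\eta$. Then for almost every $F\in V^m$ we have
$|\lambda(F)|\succeq1$ for $\lambda\in\Lambda_k$, with a constant
depending on $F$.
\end{lemma}

\begin{proof}
By homogeneity we may take the $f_i$ independently and uniformly in the
unit ball of $V$. For $\lambda\ne0$, the probability that
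$|\lambda(f_i)|\le s$ is at most $Cs^2/|\lambda|^2$.

Choose an element $\lambda_0\in\Lambda_k$ in each set of the covering
which meets $\Lambda_k$. If $|\lambda(F)|\le\eta$ for some $\lambda$ in
that set, then $|\lambda_0(f_i)|\le2\eta$ for every $i$. Hence, for some
$B\ge1$, we have $|\lambda(F)|>\eta$ on the whole of $\Lambda_k$ outside
an event of probability at most $B^k\eta^{2m-\nu}\le B^k\eta$.

Take $\eta=\delta(2B)^{-k}$ with $0<\delta<1$, and sum over $k$. With
probability at least $1-\delta$, we get
$|\lambda(F)|\ge(2B/\delta)^{-k}$ for all $k$ and all
$\lambda\in\Lambda_k$. It remains to let $\delta\to0$.
\end{proof}

We apply the lemma with $m=2n+1$ to the forms $\alpha$, to the forms
$\beta$, and to the forms $\gamma$ for every integer $A\ge2$. These are
countably many conditions, so we can fix $F\in V^{2n+1}$ satisfying all of
them. From now on, constants may depend on $F$. Taking \eqref{cauchy} into
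account, we have for $z\in S_k$:
\begin{gather}
w(z)\preceq|F(z)|\preceq w(z),\label{size}\\
|DF(z)v|\succeq w(z)|v|\qquad\text{for } v\in T_zX,\label{imm}\\
|F(z)-F(y)|\succeq w(z)\qquad
\text{for } y\in X,\ \|y\|\le\|z\|,\ |y-z|\ge A^{-k},\label{far}
\end{gather}
the constant in \eqref{far} depending on $A$. By \eqref{size} and
\eqref{convert},
\begin{equation}\label{proper}
|F|\ge c\,w^{1/2}\quad\text{and hence}\quad L\le C\log(e+|F|)
\qquad\text{on } X .
\end{equation}
Thus $F:X\to\C^{2n+1}$ is proper and nowhere zero, and it is an immersion
by \eqref{imm}.

\subsection*{The tubular neighbourhood}

Let $z\in S_k$ and $y\in X$ be distinct points, and put $p=F(z)$, $q=F(y)$
and $d=|y-z|$. Let $v$ be the orthogonal projection of $y-z$ to $T_zX$. By
(G3) we have $|y-z-v|\preceq d^2$. If $d\le2^{-k-1}$, Taylor's formula and
\eqref{cauchy} give
\begin{equation}\label{taylor}
|q-p-DF(z)v|\preceq w(z)\,d^2 .
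\end{equation}
Comparing with \eqref{imm}, we can fix an integer $A\ge4$ so large that
\begin{equation}\label{near}
|q-p|\succeq w(z)\,d\qquad\text{whenever } d\le A^{-k}.
\end{equation}
We use \eqref{far} with this value of $A$. Since two points can always be
ordered so that $\|y\|\le\|z\|$, it follows from \eqref{far} and
\eqref{near} that $F$ is injective on $X$. Therefore $Y=F(X)$ is a closed
submanifold, biholomorphic to $X$.

Let us prove that, for $M$ large enough,
\begin{equation}\label{reach}
\dist(q-p,T_pY)\le C\,\frac{L(z)^M}{w(z)}\,|q-p|^2 .
\end{equation}
If $d\le A^{-k}$, then \eqref{taylor} and \eqref{near} give
$\dist(q-p,T_pY)\preceq|q-p|^2/w(z)$, and we conclude by \eqref{convert}.

If $d\ge A^{-k}$, the left hand side of \eqref{reach} is at most $|q-p|$,
so it suffices to check that $|q-p|\ge c\,w(z)L(z)^{-M}$. When
$\|y\|\le\|z\|$, this follows from \eqref{far} and \eqref{convert}.
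Otherwise $y\in S_l$ with $l\ge k$, and $d\ge A^{-l}$. Exchanging the
roles of the two points, we get
$$|q-p|\ge c\,w(y)L(y)^{-M}\ge c'\,w(z)L(z)^{-M}.$$
The last inequality holds because $w(y)\ge w(z)$, and the function
$s(1+\log s)^{-M}$ is continuous and positive on $[1,\infty)$ and
increasing for large $s$. This proves \eqref{reach}.

Finally, $1+|p|\preceq w(z)$ by \eqref{size}. Using \eqref{convert} and
\eqref{proper}, we see that \eqref{reach} implies property (b).

\subsection*{Glueing and the volume estimate}

It remains to prove (a). We shall glue a potential to a steep affine
function of $\|z\|$, chosen smaller than the potential on an inner level
and larger on an outer one. This is the classical proof of the comparison
principle \cite{BT}; the same glueing is applied to K\"ahler potentials in
\cite{Bru}.

Let $r$ be large, and let $K=\{z\in X:|F(z)|\le r\}$, a nonempty compact
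set. Choose $z_0\in K$ with $R=\|z_0\|$ maximal, and let $k$ be such that
$z_0\in S_k$. By \eqref{size} we have $W(R)=w(z_0)\preceq r$. By (G1),
\eqref{pair} and \eqref{lip}, it follows that $|F|\preceq r$ on
$$D=\{z\in X:\|z\|<R+2^{-k}\}.$$
Hence the plurisubharmonic function
$$u=\log\big(1+|F|^2/r^2\big)$$
satisfies $0<u\le C_1k$ on $D$, with $C_1$ independent of $r$. Set
$$\psi(z)=2^{k+1}C_1k\,\big(\|z\|-R\big).$$
The function $\max(u,\psi)$ is continuous and plurisubharmonic on $D$. It
equals $u$ near $X_R\supset K$, and it equals $\psi$ outside the compact
subset $X_{R+2^{-k-1}}$ of $D$. By Stokes' theorem, (G4) and
\eqref{radii},
$$\int_K(\ddc u)^n\le\int_D\big(\ddc\max(u,\psi)\big)^n
=\int_D(\ddc\psi)^n\le C\,2^{kn}k^{n+1}.$$
On $K$ we have
$$\ddc u\ge\frac{\ddc|F|^2}{r^2(1+|F|^2/r^2)^2}\ge\frac{\ddc|F|^2}{4r^2},$$
and $(\ddc|F|^2)^n$ is a constant multiple of the induced volume form.
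Thus $\Vol_Y(r)\le C\,r^{2n}2^{kn}k^{n+1}$.

Now \eqref{big} and \eqref{proper}, at the point $z_0$, give
$2^k\le Ck^2\log r$. In particular $k\le C\log\log r$, and so
\begin{equation}\label{volume}
\Vol_Y(r)\le C\,r^{2n}(\log r)^n(\log\log r)^{3n+1}.
\end{equation}
This proves Theorem \ref{thm}.

\subsection*{The induced metric}

We deduce Corollary \ref{cor}. The metric induced on $Y$ is K\"ahler, and
it is complete because $Y$ is closed. Its balls are contained in Euclidean
balls of the same radius, so (a) gives polynomial volume growth.

Letting $q\to p$ in (b), we see that the second fundamental form of $Y$ is
bounded, say by $\kappa>0$, and tends to zero at infinity. By the Gauss
equation, the curvature is bounded and tends to zero as well. A geodesic
of $Y$ is a space curve of curvature $\le\kappa$, so it cannot return to
its starting point within length $\pi/(2\kappa)$. By Klingenberg's lemma,
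the injectivity radius is positive. Lastly, near each of its points $Y$ is
the graph of a holomorphic map with differential of norm $\le 1$, over a
ball of radius $c/\kappa$ in the tangent space. The Cauchy inequalities
then bound all the covariant derivatives of the curvature.

\subsection*{Optimality of the exponent}

We now prove Proposition \ref{prop}. Suppose that $\varphi\le0$ is smooth
and strictly plurisubharmonic on $Y$. Then $v=e^\varphi$ is strictly
plurisubharmonic, and $\dd v\wedge\dc v\le\ddc v$. Let $u=\log(1+|p|^2)$
on $Y$, fix $\tau>\min u$, and put
$$m_j(t)=\int_{\{u<t\}}(\ddc u)^j\wedge(\ddc v)^{n-j},
\qquad 0\le j\le n,\quad t\ge \tau .$$
These functions are positive and nondecreasing. If $t$ is a regular value
of $u$, two applications of Stokes' theorem give
$$m_n(t)=e^{-nt}\int_{\{u<t\}}(\ddc|p|^2)^n .$$
By hypothesis, this is $O(t^n)$.

For $j<n$, let $T=(\ddc u)^j\wedge(\ddc v)^{n-j-1}$. At a regular value,
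Stokes' theorem and the coarea formula give
\begin{gather*}
m_j(t)=\frac{\dd}{\dd t}\int_{\{u<t\}}\dd u\wedge\dc v\wedge T,\qquad
m_{j+1}(t)=\frac{\dd}{\dd t}\int_{\{u<t\}}\dd u\wedge\dc u\wedge T,\\
m_j'(t)\ge\frac{\dd}{\dd t}\int_{\{u<t\}}\dd v\wedge\dc v\wedge T .
\end{gather*}
Since $T$ is positive, the Cauchy--Schwarz inequality yields
$m_j^2\le m_{j+1}m_j'$ at regular values, hence almost everywhere. The
function $1/m_j$ is positive and nonincreasing, so
$$\frac1{m_j(t)}\ge\int_t^\infty\frac{m_j'(s)}{m_j(s)^2}\,\dd s
\ge\int_t^\infty\frac{\dd s}{m_{j+1}(s)} .$$
Combining these $n$ inequalities, we get
$$\frac1{m_0(\tau)}\ge\frac1{(n-1)!}
\int_{\tau}^\infty\frac{(s-\tau)^{n-1}}{m_n(s)}\,\dd s=+\infty ,$$
which is absurd.

\subsection*{Remark}

The embeddings of Theorem \ref{thm} are dense among all holomorphic maps
$X\to\C^{2n+1}$, for the compact-open topology. Indeed, the components of
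a given map can be included among the coordinates of the initial embedding
$X\subset\C^N$. The map then belongs to $V^{2n+1}$, and almost every
element of that space is suitable.

\subsection*{Remark}

By Skoda's theorem \cite{Sko}, a pure dimensional analytic subset of
$\C^m$ of finite order $\rho$ is the common zero set of $m+1$ entire
functions of order at most $\rho$. Property (a) implies that $Y$ has order
zero. Hence every Stein manifold of dimension $n$ is biholomorphic to the
common zero set of $2n+2$ entire functions of order zero on $\C^{2n+1}$.

\subsection*{Remark}

We have not tried to optimize the power of $\log\log r$ in
\eqref{volume}. We do not know whether the logarithmic factor in (b) can
be removed, nor whether $2n+1$ can be replaced, for $n\ge2$, by the
dimension $[3n/2]+1$ of \cite{EG} and \cite{Sch}.

\end{document}
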